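\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Generic spectral simplicity]{Generic spectral simplicity of polygons and closed hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\geq 3$ the Dirichlet and Neumann spectra of
almost every $n$-gon are simple and disjoint. The same holds for simplices,
and for polygons of constant curvature. From the case of triangles we deduce
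that almost every closed hyperbolic surface of genus $g\geq2$ has simple
Laplace spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The simple planar $n$-gons, with vertices listed counterclockwise, form an
open subset $\Pc_n$ of $\R^{2n}$, which we equip with Lebesgue measure.
Say that a domain has \emph{jointly simple spectrum} if its Dirichlet and
Neumann spectra are both simple and have no point in common. For a polygon,
this means that its double has simple spectrum.

\begin{thm}\label{ThmFlat}
For every $n\geq3$, almost every $P\in\Pc_n$ has jointly simple spectrum.
So does almost every simplex in $\R^d$, for every $d\geq 2$.
\end{thm}

Hillairet and Judge \cite{HJ09} proved that each of the two spectra is
generically simple when $n\geq4$. In \cite{HJ11} they treated triangles and
simplices with Dirichlet or mixed conditions, leaving out the Neumann
problem. Theorem \ref{ThmFlat} supplies that case, and adds disjointness in
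all cases. It carries over to curved polygons.

\begin{thm}\label{ThmCurved}
For every $n\geq3$, almost every simple geodesic $n$-gon in the hyperbolic
plane, or in an open hemisphere, has jointly simple spectrum.
\end{thm}

It is pointed out in \cite{HJ09} that not a single closed hyperbolic surface
was known to have simple spectrum. To our knowledge the question has
remained open since. Joint simplicity for triangles allows us to settle it.

\begin{thm}\label{ThmSurface}
For every $g\geq2$, almost every point in the Teichm\"uller space of closed
orientable hyperbolic surfaces of genus $g$ has simple Laplace spectrum.
\end{thm}

Here null sets are those of the Fenchel--Nielsen coordinates. The theorems
give no explicit example. In particular they do not bear on the conjectured
simplicity for the modular surface \cite{Sar}.

To prove Theorem \ref{ThmSurface} we pinch a pants decomposition. The limit
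consists of thrice-punctured spheres, whose cuspidal multiplicities are
unknown. Earlier work on the related problem of dissolving cusp forms, by
Wolpert \cite{Wol94} and Judge \cite{J95}, had to assume something about
such multiplicities; the hypothesis of \cite{J95} was removed in
\cite{HJ18} by means of a different degeneration. We instead continue
\emph{through} the limit. A geodesic of length $\ell$ is formally a cone
point of angle $i\ell$. We construct a spectral problem that is holomorphic
in the angle, on a sector of opening greater than $\pi$, and that describes
the pinched surface up to exponentially small errors. A Phragm\'en--Lindel\"of
argument then transports a persistent multiplicity to real angles, where the
pairs of pants have become doubles of triangles.

The classical theorems on generic simplicity, due to Albert \cite{Alb} and
Uhlenbeck \cite{Uhl}, use infinite-dimensional families of perturbations.
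For another recent finite-dimensional result, on ellipses, see \cite{HJ26}.

\section{Analytic families of eigenvalue problems}

Consider Laplace eigenvalue problems parametrized by a real-analytic manifold
$M$. The underlying compact spaces may be disconnected, with a Dirichlet or
Neumann condition on each component, so that joint simplicity is an instance
of simplicity. We call the family \emph{analytic} if, locally in $M$,
bi-Lipschitz maps identify these spaces with a fixed one in such a way that
the metric is an analytic function on $M$ with values in $L^\infty$. Polygons
and simplices form analytic families, by means of piecewise linear maps
\cite[\S2]{HJ09}. So do closed hyperbolic surfaces \cite[Ch.~14]{Bus}.

Along an analytic path there is an orthonormal basis of eigenfunctions that,
together with their eigenvalues, are analytic in the parameter $t$
\cite[Ch.~VII]{Kato}. Given such an eigenvalue \emph{branch} $\lambda(t)$,
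let $V_t$ be the span of the basis elements whose branch is $\lambda$. If
$q_t$ and $n_t$ are the energy and the squared $L^2$ norm, then
\begin{equation}\label{Variation}
 \dot\lambda\cdot n_t(u)=\dot q_t(u)-\lambda\cdot\dot n_t(u)
 \qquad\text{for all }u\in V_t .
\end{equation}
The following principle is taken from \cite{HJ09}.

\begin{lem}\label{Generic}
Along an analytic path, either two branches coincide identically or the
spectrum is simple for all but countably many $t$. If $M$ is connected and
the spectrum is simple at one point of $M$, then it is simple almost
everywhere.
\end{lem}

\begin{proof}
Two distinct analytic functions agree on a countable set, and there are
countably many branches. This gives the first claim. The parameters with
simple spectrum form a $G_\delta$ set. If a coordinate ball contains one of
them, apply the first claim to the segments through that point. By Fubini's
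theorem, almost every point of the ball has simple spectrum. Now pass along
chains of overlapping balls.
\end{proof}

Below, $C$ and $\delta$ denote positive constants that may change from line
to line.

\section{Proof of Theorem \ref{ThmFlat}}

The space $\Pc_n$ is connected \cite[\S3]{HJ09}, as is the space of positively
oriented simplices. A triangle becomes an $n$-gon when $n-3$ points are marked
on its sides. By Lemma \ref{Generic} and induction on $d$, it is therefore
enough to prove the following.

\begin{prop}\label{Thin}
Let $B\subset\R^{d-1}$ contain the origin. Suppose that $d=2$ and $B$ is an
interval, or that $d\geq3$ and $B$ is a simplex with jointly simple spectrum.
Then
\[ \Omega_t=\{(x,y)\in\R\times\R^{d-1} : 0<x<1,\ y\in txB\} \]
has jointly simple spectrum for all but countably many $t>0$.
\end{prop}

As in \cite{HJ11}, we compare $\Omega_t$ with a sector and exploit the
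integrability of the derivative of a branch. We work, however, with the exact
expansion of an eigenfunction inside the sector.

In polar coordinates, $\Omega_t=\{\omega\in\Sigma_t,\ r<R(\omega)\}$ with
$1\leq R\leq1+Ct^2$. Call $\{r<1\}$ the \emph{sector} and the rest the
\emph{cap}. Fix one of the two boundary conditions. Let $\beta_k$ be the
eigenvalues of $B$; they are distinct. Let $\mu_k$ and $e_k$ be the
eigenvalues and orthonormal eigenfunctions of $\Sigma_t$. By the minimax
principle, $t^2\mu_k=(1+o(1))\beta_k$ as $t\to0$, uniformly in $k$. Put
$b=d/2-1$. In the sector, an eigenfunction with eigenvalue $\lambda>0$ has the
expansion
\[ u=r^{-b}\sum_k f_k(r)\,e_k(\omega), \]
where $f_k$ is a multiple of $J_{\nu_k}(\sqrt\lambda\, r)$ and
$\nu_k^2=\mu_k+b^2$. We write $\|f\|^2=\int_0^1f^2\,r\,dr$. Bessel's equation
gives, for $f=f_k$ and $\nu=\nu_k$,
\begin{equation}\label{Rellich}
 r^2f'(r)^2+(\lambda r^2-\nu^2)f(r)^2=2\lambda\int_0^r f(\rho)^2\rho\,d\rho .
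\end{equation}

\begin{lem}\label{Concentration}
Let $\lambda(t)$ be a positive branch. Then $t^2\lambda$ tends to some
$\beta_k$ as $t\to0$. Along a sequence $t\to0$ that depends only on the
function $\lambda$, we have $\|f_k\|\to1$ uniformly for unit vectors
$u\in V_t$.
\end{lem}

\begin{proof}
Put $E=t^2\lambda$. Formula \eqref{Variation} yields
$t\dot E=2t^2\|u_x\|^2$, so $E$ decreases to a limit $E_0\geq0$ as
$t\downarrow0$. Integration along rays gives
\begin{equation}\label{Trace}
 \int_{\Sigma_t}\sup_{1\leq r\leq R}u^2\,d\omega\leq C(1+\sqrt\lambda).
\end{equation}
Hence the mass of $u$ in the cap is $O(t)$, and $\sum\|f_k\|^2\to1$. If
$E_0=0$, the lemma follows from $\sum\mu_k\|f_k\|^2\leq\lambda=o(t^{-2})$.

Let $E_0>0$. Then $2\|u_x\|^2/\lambda=d\log E/d\log t$ is integrable against
$dt/t$ near $0$, so it tends to zero along a sequence. Since
$|u_r|\leq|u_x|+Ct|\nabla u|$, we get $\|u_r\|^2=o(\lambda)$ along this
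sequence. An integration by parts and \eqref{Trace} give
\begin{equation}\label{Radial}
 \sum_k\|f_k'\|^2\leq\|u_r\|^2+b\int_{\Sigma_t}u(1,\omega)^2d\omega=o(\lambda).
\end{equation}

Fix $\eps\in(0,1)$. We claim that $\lambda\|f\|^2\leq C_\eps\|f'\|^2$ if
$|\nu^2/\lambda-1|\geq\eps$ and $\lambda$ is large. When
$\nu^2\geq(1+\eps)\lambda$, this holds because the left side of
\eqref{Rellich} is nonnegative. When $\nu^2\leq(1-\eps)\lambda$, we have
$\lambda r^2-\nu^2\geq\eps\lambda/2$ on $J=[1-\eps/4,1]$. By Sturm comparison,
$f$ vanishes in every subinterval of $J$ of length $C_\eps\lambda^{-1/2}$.
Thus $\lambda\int_Jf^2\leq C_\eps\int_Jf'^2$, and the claim follows by
averaging \eqref{Rellich} over $J$.

By \eqref{Radial}, the modes with $|\nu_k^2/\lambda-1|\geq\eps$ have total
mass $o(1)$, for every $\eps$. The $\beta_k$ are distinct and tend to
infinity. So $E_0$ is one of them, and the corresponding mode carries mass
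$1-o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Thin}]
If $\dim V_t\geq2$, then $V_t$ contains a unit vector with $f_k=0$, contrary
to Lemma \ref{Concentration}. It remains to show that a Dirichlet branch
cannot equal a Neumann branch. If it does, then $E_0$ lies in both spectra
of $B$, so $d=2$ and $E_0>0$. The two dominant modes then have the same order
$\nu$, and $\nu^2=(1+o(1))\lambda$. Along the sequence of the lemma, both are
of the form $(\pm1+o(1))f$, where $f$ is a multiple of
$J_\nu(\sqrt\lambda\,r)$ with $\|f\|=1$.

For the Dirichlet eigenfunction, integration across the cap gives
$\int u(1,\omega)^2d\omega\leq Ct^2\lambda$. So $f(1)=O(1)$. For the Neumann
eigenfunction, test the equation against $\phi(r)e_k(\omega)$, where $\phi=0$
near $0$ and $\phi=1$ for $r\geq1/2$. This gives
\[ |f_k'(1)|=\Big|\int_{\rm cap}(\nabla u\cdot\nabla e_k-\lambda ue_k)\Big|
 \leq Ct\nu\,\|\nabla u\|_{L^2({\rm cap})}+Ct\lambda\,\|u\|_{L^2({\rm cap})}. \]
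The energy in the cap is at most $\lambda-\nu^2\|f_k\|^2=o(\lambda)$, and the
mass there is $O(t)$. Hence $f'(1)=o(\sqrt\lambda)$. At $r=1$, identity
\eqref{Rellich} now reads $o(\lambda)=2\lambda$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{ThmCurved}}

We use the deformation of \cite[\S4]{HJ09}. Near the origin of $\R^2$, the
metric
\[ \frac{d\rho^2}{(1+\kappa\rho^2)^2}+\frac{\rho^2\,d\theta^2}{1+\kappa\rho^2} \]
has curvature $\kappa$, is analytic in $\kappa$, and has straight lines as
geodesics. Take a Euclidean $n$-gon with jointly simple spectrum. By Lemma
\ref{Generic} it keeps this property for all but countably many small
$\kappa$. Rescaling the metric gives one example in curvature $1$ and one in
curvature $-1$. In this model, the $n$-gons of a hemisphere form $\Pc_n$, and
the hyperbolic ones form the set of $P\in\Pc_n$ inside the unit disc. Both
sets are connected, so Lemma \ref{Generic} proves Theorem \ref{ThmCurved}.

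We need a variant for several triangles at once. Let $\Gc$ be the following
trivalent graph with $2g-2$ vertices. For $g=2$, it consists of two loops
joined by an edge. For $g\geq3$, it is a cycle in which opposite vertices are
also joined. Thus $\Gc$ has a Hamiltonian path, and two distinct vertices share
at most one edge. It has $N=6g-6$ half-edges $h$.

Assign a weight $c_e>0$ to each edge $e$, and put $c_h=c_e$ for $h\subset e$.
For small $\alpha>0$, let $T_v$ be the hyperbolic triangle with angles
$c_h\alpha/2$, where $h$ runs over the half-edges at the vertex $v$. Let
$Z_\alpha$ be the disjoint union of the doubles of the $T_v$.

\begin{prop}\label{Cones}
For almost every $(c_e)$, the positive eigenvalues of $Z_\alpha$ are simple
for almost every small $\alpha>0$.
\end{prop}

\begin{proof}
By Fubini's theorem we may take $\alpha=1$ and let $(c_e)$ range over the
weights for which all the $T_v$ exist. Proposition \ref{Thin} with $B=(-1,1)$,
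followed by the deformation above, yields an isosceles hyperbolic triangle
with jointly simple spectrum. Parametrize hyperbolic triangles by their
angles. By Lemma \ref{Generic}, almost every triangle and almost every
isosceles triangle has jointly simple spectrum. So this holds almost surely
for each $T_v$.

Let $v\neq v'$. Fix the weights of the edges at $v'$, and multiply the other
weights at $v$ by a parameter $\tau$. As $\tau$ increases and the angle sum of
$T_v$ approaches $\pi$, this triangle shrinks to a point while its shape
converges. Its positive eigenvalues therefore tend to infinity, and no
positive branch is constant. So $T_v$ and $T_{v'}$ share a positive eigenvalue
for only countably many $\tau$. Apply Fubini's theorem again.
\end{proof}

\section{Pinching a pants decomposition}

Let $X_t$ be the closed surface of genus $g$ glued from pairs of pants
according to $\Gc$, with lengths $\ell_e=c_et$ and no twists. Let $Z_0$ be the
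union of $2g-2$ thrice-punctured spheres, with cusps indexed by the
half-edges. The surfaces $X_t$, $Z_0$ and $Z_\alpha$ are all described near
their thin parts by the metric
\begin{equation}\label{Metric}
 \frac{dx^2}{a}+a\,d\theta^2,\qquad a=x^2+p,\qquad\theta\in\R/\Z .
\end{equation}
For $p=\ell^2$ this is a collar about the geodesic $x=0$ of length $\ell$. For
$p=0$ and $x>0$ it is a cusp. For $p=-\alpha^2$ and $x>\alpha$ it is a cone of
angle $\alpha$.

Given $p=(p_1,p_2,p_3)$ near $0$, consider the hyperbolic sphere with three
ends of these types. Fix an analytic function $x_1$ with $0<x_1(0)\leq1$, and
let $K_p$ be what remains after deleting the ends $x<x_1(p_k)$.

\begin{lem}\label{Thick}
There are bi-Lipschitz maps $K_0\to K_p$, preserving $\theta$ on the boundary,
such that the pulled-back metric is analytic in $p$ near $0$, with values in
$L^\infty$.
\end{lem}

\begin{proof}
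The surface $K_p$ is the double of a hexagon bounded by three geodesics and
three arcs $x=x_1(p_k)$, $0\leq\theta\leq1/2$. In the hyperboloid model, the
inward unit normals of the geodesics satisfy
$\langle n_i,n_j\rangle=-\cosh(\sqrt{p_k}/2)$ for $\{i,j,k\}=\{1,2,3\}$. This
Gram matrix is analytic in $p$ and nondegenerate at $p=0$. So the $n_i$ can be
chosen analytic in $p$. In the $k$th end,
\[ \langle\,\cdot\,,n_i\rangle=\sqrt{x^2+p_k}\;
   \frac{\sinh(\sqrt{p_k}\,\theta)}{\sqrt{p_k}}, \]
and $\langle\,\cdot\,,n_j\rangle$ is the same expression in $1/2-\theta$. At
$p=0$ these two functions are coordinates on the hyperbolic plane. By the
implicit function theorem, the three arcs, parametrized by $\theta$, are
analytic in $p$. Hence so are the geodesic sides, parametrized proportionally
to arclength. In the Klein model, extend the displacement of the boundary by a
bounded linear extension operator for Lipschitz functions. Adding the identity
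gives the required map of hexagons, which we double.
\end{proof}

We write $K$ for the disjoint union of the $2g-2$ thick parts, identified with
a fixed surface by Lemma \ref{Thick}.

Next we describe the solutions that do not depend on $\theta$. Write
$\lambda=1/4+r^2$ and $s=1/2+ir$. For $r\neq0$ near the real axis, the
equation $(au')'+\lambda u=0$ has the basis of solutions $\psi_{\pm r}$, where
\[ \psi_r=x^{-s}\,{}_2F_1\Big(\frac s2,\frac{s+1}2;s+\frac12;-\frac p{x^2}\Big). \]
For $p=\ell^2$, the even and odd solutions on the collar are
\[ {}_2F_1\Big(\frac s2,\frac{1-s}2;\frac12;-\frac{x^2}{\ell^2}\Big),\qquad
 x\cdot{}_2F_1\Big(\frac{1+s}2,1-\frac s2;\frac32;-\frac{x^2}{\ell^2}\Big). \]
By the connection formula at infinity, on $x>0$ they are multiples of
$\ell^{2ir}\sigma_\pm\psi_r+\psi_{-r}$, with
\[ \sigma_+=\frac{\Gamma(-ir)\,\Gamma(s/2)^2}{\Gamma(ir)\,\Gamma((1-s)/2)^2},
 \qquad \sigma_-=\sigma_+\tan^2\frac{\pi s}2 . \]
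Both are unimodular for real $r$ and equal $-1$ at $r=0$.

Let $u$ be an eigenfunction on $X_t$ with $r>0$. On the half-collar $h$, with
$x>0$ there, write its zeroth Fourier coefficient as
$A_h\psi_r+B_h\psi_{-r}$. The vectors $A,B\in\C^N$ then satisfy
\begin{equation}\label{Collar}
 A=t^{2ir}\,U(r)B .
\end{equation}
Here $U$ has one $2\times2$ block for each edge $e$, with eigenvalues
$c_e^{2ir}\sigma_\pm$ on the vectors $(1,\pm1)$. It is unitary for real $r$,
and $U(0)=-I$.

Each component of $Z_0$ is the quotient of the hyperbolic plane by
$\Gamma(2)$. Its scattering matrix \cite{Hux} has diagonal and off-diagonal
entries
\[ \frac{\xi(2s-1)}{\xi(2s)}\cdot\frac{2^{1-2s}}{2^{2s}-1}
 \qquad\text{and}\qquad
 \frac{\xi(2s-1)}{\xi(2s)}\cdot\frac{1-2^{1-2s}}{2^{2s}-1}, \]
where $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$. Let $\Phi(r)$ be the resulting
$N\times N$ matrix. It is analytic and unitary for real $r$, and $\Phi(0)=-I$.

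We use the following standard facts \cite{Iwa}. Put $y=1/x$, let $r$ be real,
and consider the solutions of the eigenvalue equation on $Z_0$ whose nonzero
Fourier modes decay in the cusps. Their zeroth coefficients are exactly the
functions
\begin{equation}\label{Eisenstein}
 y^{\frac12+ir}A+y^{\frac12-ir}\Phi(r)A\quad(r\neq0),\qquad
 y^{\frac12}\big(2i\log y+\Phi'(0)\big)A\quad(r=0),
\end{equation}
with $A\in\C^N$. Indeed, the Eisenstein series, or their $r$-derivatives at
$0$, realize these, and Green's formula bounds the dimension by $N$. Nonzero
solutions with $A=0$ are cusp forms. They occur for a discrete set of $r$,
which does not contain $0$ \cite{Otal}.

Set $W=U\Phi$ and write $W(r)=I+irQ+O(r^2)$.

\begin{lem}\label{Weights}
The weights can be chosen so that the conclusion of Proposition \ref{Cones}
holds, $Q$ has distinct eigenvalues, and for small $t$ every multiple
eigenvalue of $X_t$ exceeds $1/4$.
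\end{lem}

\begin{proof}
We show that the last two conditions also hold for almost all weights. We have
$Q=2\,{\rm diag}(\log c_h)+Q_0$, with $Q_0$ Hermitian and independent of the
weights. By the formulas above, the entry of $Q_0$ linking the two halves of
an edge is $2\log2-\pi$ for a loop and $-\pi$ otherwise. So the $2\times2$
diagonal block of $Q_0$ at each edge has distinct eigenvalues. When the
numbers $\log c_e$ are far apart, the eigenvalues of $Q$ are close to those of
its diagonal blocks, and hence are distinct. The discriminant of $Q$ is thus a
nonzero polynomial in the $\log c_e$.

Number the eigenvalues of $X_t$ as $0=\lambda_0<\lambda_1\leq\cdots$. Otal and
Rosas \cite{OR} proved that $\lambda_{2g-2}>1/4$. Burger \cite{Bur} proved that
$\lambda_j/t\to\gamma_j/(2\pi^2)$ for $j\leq2g-3$, where the $\gamma_j$ are the
eigenvalues of the form $\sum_ec_e(f(e^+)-f(e^-))^2$ on functions on the
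vertices of $\Gc$. If the weights are positive on a Hamiltonian path and zero
elsewhere, this form is a Jacobi matrix and has simple spectrum. So its
discriminant is a nonzero polynomial in the $c_e$.
\end{proof}

Fix such weights. Limits of branches under pinching were studied by Wolpert
\cite{Wol92} and Judge \cite{J02}. We include a proof of the statement we need.

\begin{prop}\label{Limit}
Every branch $\lambda(t)$ of $X_t$ has a finite limit as $t\to0$.
\end{prop}

\begin{proof}
Assume $\lambda>0$. Take $x_1=1$, so that $X_t$ is the union of $K$ and the
collars $|x|\leq1$, whose area form is $dx\,d\theta$. Put $\tau=t^2$, and let a
dot denote $d/d\tau$. For a real unit eigenfunction $u\in V_t$, write
$\lambda=I+R$, where
\[ I=\sum_e\iint\frac{\ell_e^2}{a^2}u_\theta^2,\qquad
 R=\int_K|\nabla u|^2+\sum_e\iint\Big(au_x^2+\frac{x^2}{a^2}u_\theta^2\Big). \]
By \eqref{Variation} and Lemma \ref{Thick},
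\begin{equation}\label{Deriv}
 \tau\dot\lambda\geq-I-C\tau\int_K(|\nabla u|^2+\lambda u^2).
\end{equation}
So $\Lambda=\tau\lambda$ satisfies $\dot\Lambda\geq-C\Lambda$, and has a finite
limit $\Lambda_0$.

In the collar $e$, the $n$th Fourier coefficient solves
$-(au_n')'+k^2u_n/a=\lambda u_n$, with $k=2\pi|n|$. Let $I_n$ and $R_n$ be its
contributions to $I$ and $R$, and write $\ell=\ell_e$. Take a cutoff $\chi$ that
equals $1$ for $|x|\leq1/2$ and vanishes at $\pm1$. Multiply the equation by
$\phi^2\bar u_n$, where $\phi=\chi a^{-1/2}$. Since
$\re\,u_n'(\phi^2\bar u_n)'\geq-\phi'^2|u_n|^2$ and $a\phi'^2\leq C/a$, we get
$\int\chi^2k^2a^{-2}|u_n|^2\leq(\lambda+C)\int a^{-1}|u_n|^2$. As $a\geq1/4$
where $\chi\neq1$, it follows that
\begin{equation}\label{Agmon}
 I_n\leq\ell^2(\lambda k^{-2}+C)(I_n+R_n)\qquad(n\neq0).
\end{equation}

Suppose that $\Lambda_0>0$, so that $\lambda\to\infty$. Let $\rho$ equal $1$ on
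$K$ and $|x|$ on the collars. Testing against $\rho^2u$ gives
$\lambda\|\rho u\|^2\leq CR+C\sqrt R\,\|\rho u\|$, whence
$\lambda\int_Ku^2\leq CR$. By \eqref{Deriv}, $\dot\Lambda\geq R/2>0$ for small
$\tau$. In particular $\eps=\Lambda-\Lambda_0$ is positive.

For the modes with $k^2>c_e^2\Lambda_0$, inequality \eqref{Agmon} gives
$I_n\leq CR_n$ uniformly. For the finitely many other modes with $n\neq0$, put
\[ F=a^2|u_n'|^2+(\lambda a-k^2)|u_n|^2,\qquad\text{so that}\quad
 F'=2\lambda x|u_n|^2 . \]
The integral of $F$ over $\ell\leq|x|\leq2\ell$ is at most $C\ell^2R_n$. By
monotonicity, $F\leq C\ell R_n$ for $|x|\leq\ell$. Since
$\lambda a-k^2\geq\lambda x^2+c_e^2\eps$, we obtain
\[ I_n\leq R_n+\frac{k^2}{\ell^2}\int_{-\ell}^{\ell}|u_n|^2
 \leq R_n+\frac{CR_n}{\ell}\int_\R\frac{dx}{\lambda x^2+c_e^2\eps}
 \leq\frac{CR_n}{\sqrt\eps}. \]
Hence $\lambda\leq CR/\sqrt\eps$, and
$\tau\dot\eps\geq\tau R/2\geq\delta\sqrt\eps$. Thus the positive function
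$\sqrt\eps$ has derivative at least $\delta/2$ with respect to $\log\tau$. This
is impossible as $\log\tau\to-\infty$.

So $\Lambda_0=0$. By \eqref{Deriv} and \eqref{Agmon},
$\dot\lambda/\lambda\geq-C(1+\lambda)$. For small $\tau$ the right side exceeds
$-1/(2\tau)$, so $\lambda\leq C\tau^{-1/2}$. Therefore
$\dot\lambda/\lambda\geq-C\tau^{-1/2}$. This bound is integrable, and the
proposition follows.
\end{proof}

\section{Analytic continuation in the cone angle}

Let $\Sc=\{0<|\alpha|<\eps,\ |\arg\alpha|<3\pi/4\}$, where $\eps$ may be
decreased as needed. Call a bounded holomorphic function $f$ on $\Sc$
\emph{nearly even} if
\[ |f(\alpha)-f(-\alpha)|\leq Ce^{-\delta/|\alpha|}
 \qquad\text{whenever }\pm\alpha\in\Sc . \]
The first lemma combines two classical facts, the Ramis--Sibuya theorem and
Watson's lemma; see \cite{Bal}.

\begin{lem}\label{Watson}
If $f$ is nearly even and $f(it_j)=O(e^{-\delta/t_j})$ for a sequence
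$t_j\downarrow0$, then $f=0$.
\end{lem}

\begin{proof}
Apply Cauchy's formula to $F(w)=f(\sqrt w)$ on the slit disc $|w|<\eps^2/2$,
$-3\pi/4<\arg w<5\pi/4$. We get $F(w)=\int(v-w)^{-1}d\mu(v)$, where $\mu$ is a
finite measure on the circle and the slit. Its density on the slit is
$O(e^{-\delta/\sqrt{|v|}})$. For small real $w$ of either sign, we have
$|v-w|\geq|v|/2$ on the support of $\mu$. Expanding the kernel gives numbers
$a_l$ such that, for all $m\geq1$,
\[ \Big|F(w)-\sum_{l<m}a_lw^l\Big|\leq2|w|^m\int|v|^{-m-1}d|\mu|
 \leq C^{m}(2m)!\,|w|^m . \]
Taking $w=-t_j^2$ shows that every $a_l$ vanishes. Optimizing in $m$ then gives
$|f(\alpha)|\leq Ce^{-\delta/\alpha}$ for $\alpha>0$.

For large $\omega_0$, the function $G(\omega)=f((\omega+\omega_0)^{-3/2})$ is
bounded and holomorphic on $\re\omega\geq0$. On the positive axis it decays
faster than any exponential. The Phragm\'en--Lindel\"of principle, applied in
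the two quadrants and then in the half-plane, gives
$|e^{m\omega}G(\omega)|\leq\sup|G|$ for every $m>0$. So $G=0$.
\end{proof}

\begin{lem}\label{Transport}
Let $\Lc(r,\alpha)$ be bounded operators between two Hilbert spaces,
holomorphic for $r$ near $r_0\in\R$ and $\alpha\in\Sc$. Assume that, uniformly
in $r$ and in operator norm, $\Lc$ is nearly even and tends to $\Lc(r,0)$ as
$\alpha\to0$. Assume that $\Lc(r_0,0)$ is Fredholm of index zero and that
$\Lc(r,0)$ is invertible for nonreal $r$ near $r_0$. Suppose that $r_j\to r_0$,
that $t_j\downarrow0$, and that $\Lc(r_j,it_j)$ has norm $O(e^{-\delta/t_j})$ on
some two-dimensional subspace.

Then for each small $\alpha\in\Sc$ there is an $r(\alpha)$ with
$\dim\ker\Lc(r(\alpha),\alpha)\geq2$, and $r(\alpha)\to r_0$ as $\alpha\to0$.
\end{lem}

\begin{proof}
Let $d=\dim\ker\Lc(r_0,0)$; the last hypothesis forces $d\geq2$. Near
$(r_0,0)$, the Schur complement is a $d\times d$ matrix $M(r,\alpha)$ such that
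$\Lc$ equals ${\rm diag}(I,M)$ up to uniformly invertible factors. It is
holomorphic and nearly even. Two singular values of $M(r_j,it_j)$ are
exponentially small in $1/t_j$. Hence so are its determinant and its minors
$M_l$ of size $d-1$.

Choose a small circle about $r_0$ on and inside which $\det M(\cdot,0)$ vanishes
only at $r_0$. For small $\alpha$, the function $\det M(\cdot,\alpha)$ has a
fixed number of zeros $\rho_1(\alpha),\dots,\rho_m(\alpha)$ inside the circle,
and they tend to $r_0$. Given constants $b_l$, put $M_b=\sum b_lM_l$ and
\[ f_b(\alpha)=\prod_{\nu=1}^mM_b(\rho_\nu(\alpha),\alpha). \]
By Newton's identities, $f_b$ is a polynomial in the integrals
$\oint M_b^{\,q}\,\partial_r\log\det M\,dr$, $1\leq q\leq m$. So it is nearly
even.

By the maximum principle, $\prod|r-\rho_\nu|\leq C|\det M|$ inside the circle.
Thus some $\rho_\nu(it_j)$ is exponentially close to $r_j$, and $f_b(it_j)$ is
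exponentially small. By Lemma \ref{Watson}, $f_b=0$ for every $b$. For fixed
$\alpha$, this says that a product of linear forms in $b$ vanishes identically.
One factor must vanish, so all the minors $M_l$ vanish at some
$\rho_\nu(\alpha)$.
\end{proof}

We now construct the nearly even functions that will replace the thin parts.
The substitution $x=\sqrt p\,\cot(\sqrt p\,y)$ turns \eqref{Metric} into
$a\,(dy^2+d\theta^2)$. For $p=-\alpha^2$, a Fourier mode with $k=2\pi|n|\neq0$
satisfies
\begin{equation}\label{Mode}
 w''=(k^2-\lambda a)\,w,\qquad a=\frac{\alpha^2}{\sinh^2(\alpha y)} .
\end{equation}
A cone or cusp corresponds to $Y\leq y<\infty$. A collar corresponds to
$\alpha=i\ell$ and $Y\leq y\leq\pi/\ell-Y$.

\begin{lem}\label{Ends}
Let $\lambda$ range over a bounded disc, and fix $Y\geq1$ large enough. There
are functions $m_k(\lambda,\alpha)$, defined for $\alpha\in\Sc\cup\{0\}$ and
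holomorphic for $\alpha\in\Sc$, with the following properties, uniformly in $k$
and $\lambda$.
\begin{enumerate}
\item[(a)] We have $|m_k-k|\leq1$ and
$m_k(\lambda,\alpha)=m_k(\lambda,0)+O(|\alpha|^2)$. Moreover $m_k-k$ is nearly
even.
\item[(b)] For $\alpha\geq0$ we have $m_k=-w'(Y)/w(Y)$, where $w$ is the solution
of \eqref{Mode} that decays as $y\to\infty$. In this case $\im m_k$ is a
nonpositive multiple of $\im\lambda$.
\item[(c)] If $\lambda>0$ and $u$ solves \eqref{Mode} on a collar, then
\[ |u'(Y)+m_k(\lambda,i\ell)\,u(Y)|
 \leq Ce^{-\delta/\ell}\big(|u(Y)|+|u(\pi/\ell-Y)|\big). \]
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y_1=1/(2|\alpha|)$. Let $\gamma$ consist of the segment $[Y,Y_1]$ followed
by the ray from $Y_1$ with argument $-\frac12\arg\alpha$. For $\alpha=0$ take
$\gamma=[Y,\infty)$. Along $\gamma$, the real part of $y$ increases, and
$\alpha y$ stays within distance $1/2$ of the sector $|\arg|\leq3\pi/8$. Since
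$\pi\sin(\pi/8)>1$, it stays away from the nonzero zeros of $\sinh$. Hence
$|a|\leq C|y|^{-2}$ and $\int_\gamma|a|\,|dy|\leq C/Y$, with $C$ absolute. For
large $Y$, the equation
\[ f(y)=1-\lambda\int_y^\infty\frac{1-e^{-2k(y'-y)}}{2k}\,a(y')f(y')\,dy' \]
along $\gamma$ is solved by iteration, and $|f-1|,|f'|\leq1/4$. Then
$w_\alpha=e^{-k(y-Y)}f$ solves \eqref{Mode}. Define
$m_k=-w_\alpha'(Y)/w_\alpha(Y)=k-f'(Y)/f(Y)$. By Cauchy's theorem, the iterates
at $Y$ do not change when $Y_1$ and the direction of the ray are varied
slightly. So we may keep $\gamma$ locally fixed, and $m_k$ is holomorphic.

If $\pm\alpha\in\Sc$, then $w_\alpha$ and $w_{-\alpha}$ solve the same equation
on $[Y,Y_1]$. Their Wronskian is constant, and at $Y_1$ it is
$O(e^{-2k(Y_1-Y)})$. So $m_k-k$ is nearly even. The Wronskian of $w_\alpha$ and
$w_0$ obeys the same bound at $Y_1$, and its derivative is
$O(|\alpha|^2e^{-2k(y-Y)})$. This proves (a).

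For $\alpha\geq0$ the contour is real, and
$m_k|w(Y)|^2=\int_Y^\infty(|w'|^2+(k^2-\lambda a)|w|^2)$. This proves (b).

On a collar we have $0<k^2-\lambda a\leq k^2$, because $Y$ is large. So $|u|$ is
bounded by the sum $S$ of its absolute values at the endpoints. Then
$|u''|\leq k^2S$ and $|u'(Y_1)|\leq Ck^2S$. The Wronskian of $u$ and $w_{i\ell}$
is therefore $O(k^2e^{-k(Y_1-Y)}S)$. Evaluating it at $Y$ gives (c).
\end{proof}

\section{Proof of Theorem \ref{ThmSurface}}

By Lemma \ref{Generic}, it is enough to find one $X_t$ with simple spectrum.
Suppose there is none. Then some branch $\lambda(t)$ has multiplicity at least
two for all small $t$. By Lemma \ref{Weights} and Proposition \ref{Limit},
\[ \lambda(t)=\tfrac14+r(t)^2,\qquad r(t)>0,\qquad r(t)\to r_0\in[0,\infty). \]
We will exclude both $r_0=0$ and $r_0>0$.

Let $r$ range over a small complex disc about $r_0$, put $\lambda=1/4+r^2$, and
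choose $Y$ by Lemma \ref{Ends}. Cut all the ends at $y=Y$; that is, take
$x_1(p)=\sqrt p\,\cot(\sqrt p\,Y)$. Let $\Hc=H^1(K)$, with antidual $\Hc^*$. For
$u\in\Hc$, let $u_{h,n}$ be the Fourier coefficients of its trace on the
boundary circle $h$, and put $Du=(u_{h,0})_h\in\C^N$. Define
$L(r,\alpha):\Hc\to\Hc^*$ by
\[ \langle Lu,v\rangle=\int_K(\nabla u\cdot\nabla\bar v-\lambda u\bar v)
 +\sum_h\sum_{n\neq0}m_{2\pi|n|}(\lambda,c_h\alpha)\,u_{h,n}\bar v_{h,n}. \]
The integral is taken in the metric with parameters $p_h=-c_h^2\alpha^2$, and
is extended holomorphically in $\alpha^2$ by Lemma \ref{Thick}. The zeroth modes
are kept apart, as in the truncations of Lax--Phillips and Colin de Verdi\`ere
\cite{CdV}. By Lemma \ref{Ends}(a), $L$ is nearly even and tends to $L(r,0)$ as
$\alpha\to0$. It is the sum of a coercive and a compact operator, so it is
Fredholm of index zero. Green's formula gives it two interpretations.

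First, let $\alpha\geq0$. By Lemma \ref{Ends}(b), the equation $Lu=D^*\eta$ says
that $u$ extends to a solution of the eigenvalue equation on $Z_\alpha$, away
from the cone points, whose nonzero modes decay and whose zeroth modes have
Cauchy data $(Du,\eta)$ at $y=Y$.

Second, let $u$ be an eigenfunction of $X_t$ with eigenvalue $\lambda(t)$, and
let $\eta$ be the vector of $y$-derivatives of its zeroth modes at $Y$. By Lemma
\ref{Ends}(c),
\begin{equation}\label{Quasi}
 \|L(r(t),it)\,u-D^*\eta\|\leq Ce^{-\delta/t}\|u\|_\Hc .
\end{equation}
Restriction to $K$ is injective on eigenfunctions, by unique continuation. So
\eqref{Quasi} holds on a space of dimension two.

\subsection*{The case $r_0=0$}
Choose two eigenfunctions whose pairs $(u,\eta)$ are orthonormal in
$\Hc\oplus\C^N$. The map $(u,\eta)\mapsto L(0,0)u-D^*\eta$ is Fredholm. So by
\eqref{Quasi}, along a sequence $t\to0$ these pairs converge to two independent
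solutions on $Z_0$. The limits have zeroth modes
$y^{1/2}(2i\log y+\Phi'(0))A_0$. The two vectors $A_0$ are independent, since
there is no cusp form at $r=0$.

For each of the two eigenfunctions, write the zeroth modes as
\[ A\psi_r+B\psi_{-r}
 =(A+B)\,\frac{\psi_r+\psi_{-r}}2+r(A-B)\,\frac{\psi_r-\psi_{-r}}{2r}. \]
Near $y=Y$, the two quotients converge in $C^1$ to $y^{1/2}$ and
$iy^{1/2}\log y$. Hence $A+B\to\Phi'(0)A_0$, $rA\to A_0$ and $rB\to-A_0$.
Insert $U(r)=-I+rU'(0)+O(r^2)$ into \eqref{Collar}. We find
\[ \frac{t^{-2ir}-1}{r}\cdot rA=-(A+B)+U'(0)\,rB+o(1)
 \longrightarrow-\big(\Phi'(0)+U'(0)\big)A_0=iQA_0 . \]
The scalar on the left is the same for both eigenfunctions. So the two vectors
$A_0$ are eigenvectors of $Q$ with the same eigenvalue. This contradicts Lemma
\ref{Weights}.

\subsection*{The case $r_0>0$}
We replace the oscillating factor $t^{2ir}$ in \eqref{Collar} by a constant $z$.
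Given $B\in\C^N$, put $A=zU(r)B$ and $\Psi_h=A_h\psi_r+B_h\psi_{-r}$, with
parameter $p_h=-c_h^2\alpha^2$. Define
\[ \Lc_z(r,\alpha)(u,B)=\big(Lu-D^*\partial_y\Psi(Y),\ Du-\Psi(Y)\big)
 \in\Hc^*\oplus\C^N . \]
This family is holomorphic, nearly even, and Fredholm of index zero. If $r$ and
$\alpha$ are real, then $\psi_{-r}=\bar\psi_r$ and
$\im(\bar\psi_r\,\partial_y\psi_r)=r$. So any two vectors $\Psi,\tilde\Psi$ of
zeroth modes satisfy
\begin{equation}\label{Flux}
 \langle\partial_y\Psi,\tilde\Psi\rangle-\langle\Psi,\partial_y\tilde\Psi\rangle
 =2ir\big(\langle A,\tilde A\rangle-\langle B,\tilde B\rangle\big).
\end{equation}
Call $z$ \emph{regular} if $|z|=1$ and $I-zW(r_0)$ is invertible. All but
finitely many points of the unit circle are regular.

\begin{lem}\label{Real}
Let $z$ be regular. If $\alpha\geq0$ is small and $r$ is nonreal and close to
$r_0$, then $\Lc_z(r,\alpha)$ is invertible.
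\end{lem}

\begin{proof}
By \eqref{Eisenstein}, an element of $\ker\Lc_z(r_0,0)$ has $A=zW(r_0)A$, so
$A=B=0$. A unit vector $(u,B)\in\ker\Lc_z(r,\alpha)$ approaches this
finite-dimensional space as $(r,\alpha)\to(r_0,0)$. Thus $B=o(1)$, while
$\|u\|_{L^2(K)}$ stays bounded below. Take imaginary parts in
$\langle Lu,u\rangle=\langle\partial_y\Psi(Y),\Psi(Y)\rangle$. By Lemma
\ref{Ends}(b), the left side gives a number of modulus at least
$|\im\lambda|\,\|u\|^2_{L^2(K)}$. The right side gives a Hermitian form in $B$
that is smooth in $r$ and, by \eqref{Flux}, vanishes for real $r$. It is
therefore $O(|\im r|\,|B|^2)$. Since $\im\lambda=2\re r\im r$ and $r_0>0$, we
conclude that $\im r=0$.
\end{proof}

\begin{lem}\label{Countable}
For each small $\alpha>0$, there are only countably many $r$ in our disc such
that $\dim\ker\Lc_z(r,\alpha)\geq2$ for some $z$.
\end{lem}

\begin{proof}
We have $\Lc_z(u,B)=\Lc_0(u,B)-z{\mathcal R}B$, where ${\mathcal R}$ does not
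depend on $z$. When $\Lc_0(r,\alpha)$ is invertible, let ${\mathcal W}(r,\alpha)$
be the $\C^N$ component of $\Lc_0^{-1}{\mathcal R}$. Then $\ker\Lc_z$ is
isomorphic to $\ker(I-z{\mathcal W})$. It has dimension at most one if
${\mathcal W}$ has distinct eigenvalues.

Since $Q$ has distinct eigenvalues, so does $W(r)$ for small $r\neq0$, and hence
for all real $r$ outside a discrete set. Choose such a real $r_1\neq0$ in the
disc, at which $Z_0$ has no cusp form. By \eqref{Eisenstein}, $\Lc_0(r_1,0)$ is
invertible and ${\mathcal W}(r_1,0)=\Phi(r_1)U(r_1)$, which is conjugate to
$W(r_1)$. For small $\alpha$, therefore, $\Lc_0(r_1,\alpha)$ is invertible and
${\mathcal W}(r_1,\alpha)$ has distinct eigenvalues. By the analytic Fredholm
theorem, ${\mathcal W}(\cdot,\alpha)$ is meromorphic, and both properties hold
for all but countably many $r$.
\end{proof}

We can now finish the proof. Let $z$ be regular. The continuous function
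$r(t)\log t$ tends to $-\infty$, so $t^{2ir(t)}=z$ along a sequence
$t_j\downarrow0$. By \eqref{Collar} and \eqref{Quasi}, the operator
$\Lc_z(r(t_j),it_j)$ is exponentially small on a two-dimensional space. Lemmas
\ref{Transport} and \ref{Real} now provide $\eps(z)>0$ such that, for each
$\alpha\in(0,\eps(z))$, there is a real $r>0$ in the disc with
\[ \dim\ker\Lc_z(r,\alpha)\geq2 . \]

Uncountably many of the numbers $\eps(z)$ have a common positive lower bound.
By Lemma \ref{Weights}, we can fix $\alpha>0$ below this bound, and small enough
for Lemma \ref{Countable}, such that the positive eigenvalues of $Z_\alpha$ are
simple. By Lemma \ref{Countable}, a single value of $r$ serves for infinitely
many $z$.

Let $(u,B)$ and $(\tilde u,\tilde B)$ lie in the kernels for two such values
$z\neq\tilde z$. The operator $L(r,\alpha)$ is symmetric, so the left side of
\eqref{Flux} vanishes. As $U(r)$ is unitary, this gives
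$(z\bar{\tilde z}-1)\langle B,\tilde B\rangle=0$. Thus the projections of these
kernels to $\C^N$ are mutually orthogonal, and at most $N$ of them are nonzero.

For one of our values of $z$, then, every element of the kernel has $A=B=0$.
Such an element has no zeroth modes, so it extends to an eigenfunction of
$Z_\alpha$ of finite energy. Hence $1/4+r^2$ is a multiple eigenvalue of
$Z_\alpha$. This contradicts the choice of $\alpha$, and Theorem
\ref{ThmSurface} is proved. \qed

\end{document}
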